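\documentclass[10pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[T1]{fontenc}
\usepackage[margin=1in]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{{\sc Theorem}}[section]
\newtheorem{lemma}[theorem]{{\sc Lemma}}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\cof}{cof}
\DeclareMathOperator{\sym}{sym}
\DeclareMathOperator{\tr}{tr}

\begin{document}
\title{The sharp Korn first inequality for almost every shell}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study the optimal constant $K$ in Korn's first inequality, without boundary conditions, for a shell of thickness $h$ around a smooth closed surface. Assuming nothing about the curvature or the genus, we prove that $K\geq ch^{3/2}|\log h|^{-1/2-\epsilon}$ for almost every surface. The exponent $3/2$ is optimal: it is attained on a set of surfaces that is not null. For a class of surfaces with one hyperbolic belt we also compute $K$ up to a constant factor. It is governed by the arithmetic of the rotation number of the asymptotic lines. The exponents of the power laws in this class are exactly $4/3$, the new infinite sequence $3/2,5/3,7/4,\dots$, and $2$. There are also shells that obey no power law.
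\end{abstract}

\section{Introduction}
\label{sec:1}

Let $S\subset\R^3$ be a smooth compact surface with unit normal $n$, and let $\Omega=\{x+tn(x) : x\in S,\ |t|<h/2\}$ be the shell of thickness $h$ around it. Its rigidity under small displacements is measured by Korn's constant
\begin{equation}
\label{1.1}
K(S,h)=\inf_{u}\frac{\|e(u)\|_{L^2(\Omega)}^2}{\min_{A+A^T=0}\|\nabla u-A\|_{L^2(\Omega)}^2},\qquad e(u)=\tfrac12(\nabla u+\nabla u^T),
\end{equation}
where $u\in H^1(\Omega,\R^3)$ is not an infinitesimal rigid motion. Thus $1/K$ is the best constant in Korn's first inequality, the linear version of the geometric rigidity estimate of Friesecke, James and M\"uller \cite{FJM}. Korn's constant also provides a lower bound for buckling loads \cite{GT}. One always has $ch^2\leq K\leq Ch$, and the problem is to locate $K$ between these bounds.

The known answers concern special types of curvature. For shells clamped on the thin face, Grabovsky and Harutyunyan found the scaling $h^{3/2}$ in the parabolic case \cite{GH1,GH2}, and Harutyunyan found $h$ in the elliptic and $h^{4/3}$ in the hyperbolic case \cite{H1}. In \cite{H2} Harutyunyan proved the sharp interpolation inequality
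$$\|\nabla u\|^2\leq C\left(h^{-1}\|u\cdot n\|\,\|e(u)\|+\|u\|^2+\|e(u)\|^2\right)$$
for fields satisfying no boundary condition, and pointed out that the asymptotics of (\ref{1.1}) is open. Yao \cite{Yao} then obtained the scaling $h$ for closed elliptic shells. Chen and Yao \cite{CY1,CY2} obtained $h^{4/3}$ for a class of clamped annular shells on which the curvature changes sign across one closed curve. We know of no published lower bound better than $h^2$ for a closed surface whose curvature changes sign. Such a bound cannot hold for every surface, since some closed surfaces have nontrivial infinitesimal bendings \cite{CV}.

In this work we prove a bound that holds for almost every closed surface, and we show that its exponent is optimal. The exponent is $3/2$, although the results above suggest $4/3$. The loss comes from resonances of the asymptotic lines, which reflect at the parabolic curves and can wind around the shell forever. Studying these resonances we also find infinitely many new scaling laws. In particular, the sign of the Gaussian curvature and its order of vanishing do not determine the rigidity of a shell. We do not compute $K$ for every individual surface, and we do not treat shells with a free edge.

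Several of the ideas have a history. Rotation fields, and the sign of their Jacobian at elliptic points, underlie Blaschke's proof of the infinitesimal rigidity of ovaloids \cite[Chapter 12]{Sp}; for their relation to the second variation of volume see \cite{Iz}. Our measure estimate is an analogue of Wegner's estimate for random operators \cite{We}, and a qualitative ancestor for polyhedra is Gluck's theorem \cite{Gl}. Rotation numbers entered hyperbolic boundary problems in the work of John \cite{Jo}. The normal form in Section~\ref{sec:4} follows the usual averaging method for invariant tori \cite{CdV}, and the measure argument at the end of the paper is Herman's \cite{He}.

\section{Main Results}
\label{sec:2}

Let $M$ be a closed, connected, oriented surface. The embeddings $X\colon M\to\R^3$ form an open subset of $C^\infty(M,\R^3)$, and we write $K(X,h)$ for $K(X(M),h)$. The notation $a\asymp b$ means that $a/b$ is bounded above and below by positive constants.

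We use the standard notion of measure zero in infinite dimensions \cite{Ch,HSY}. A Borel subset of $C^\infty(M,\R^3)$ is \textit{null} if some compactly supported Borel probability measure vanishes on all of its translates. Countable unions of null sets are null. A property holds for \textit{almost every} embedding if it holds outside a null set.

\begin{theorem}[Korn's first inequality for almost every shell]
\label{th:2.1}
For every embedding $X_0$ there exist a neighborhood $\mathcal U$ of $X_0$, a field $V\in C^\infty(M,\R^3)$ and constants $\tau_0,h_0,C>0$, such that
\begin{equation}
\label{2.1}
\left|\left\{\tau\in[-\tau_0,\tau_0]\ :\ K(X+\tau V,h)\leq\delta h^{3/2}\right\}\right|\leq C\delta^2
\end{equation}
for all $X\in\mathcal U$, $h\in(0,h_0)$ and $\delta>0$. Consequently, for almost every embedding and every $\epsilon>0$ there is a constant $C$ such that
\begin{equation}
\label{2.2}
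\min_{A+A^T=0}\|\nabla u-A\|_{L^2(\Omega)}^2\leq \frac{C|\log h|^{1/2+\epsilon}}{h^{3/2}}\|e(u)\|_{L^2(\Omega)}^2
\end{equation}
for all small $h$ and all $u\in H^1(\Omega,\R^3)$. The exponent $3/2$ is optimal in every genus: the set of embeddings with $K(X,h)=h^{3/2+o(1)}$ is not null.
\end{theorem}

Extending $u$ by zero, one gets (\ref{2.2}) with $A=0$ on any piece of such a shell that is clamped on its thin face.

We next describe the surfaces that give optimality. Let $K_G$ be the Gaussian curvature. A closed annulus $H\subset S$ is a \textit{belt} if
\begin{itemize}
\item $K_G<0$ in the interior of $H$, while $K_G=0$ and $dK_G\neq0$ on $\partial H$;
\item the asymptotic direction on $\partial H$ is transversal to $\partial H$;
\item every asymptotic line in $H$ joins the two boundary circles.
\end{itemize}
Let $\mathcal B$ be the class of smooth radial graphs over the unit sphere that have one belt and satisfy $K_G>0$ outside it. The surfaces $|x|-\tau x_3^2/|x|=1$ with $1/2<\tau<1$ are examples.

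Crossing $H$ along one family of asymptotic lines and returning along the other defines a diffeomorphism $\Phi$ of a boundary circle. It has a natural lift to the universal cover of $H$. We denote by $\rho$ the absolute value of the rotation number of this lift, measured in full turns. We call $S\in\mathcal B$ \textit{integrable} if it is a surface of revolution or if $\rho$ is Diophantine, that is, $\dist(k\rho,\Z)\geq ck^{-C}$ for all $k\geq1$. As usual, $S$ is \textit{infinitesimally rigid} if all of its smooth infinitesimal bendings are infinitesimal rigid motions.

\begin{theorem}[Korn's constant of a shell with a belt]
\label{th:2.2}
Let $S\in\mathcal B$ be integrable. There is a real sequence with an asymptotic expansion
\begin{equation}
\label{2.3}
\vartheta_k\sim\rho k+\sum_{j\geq0}b_jk^{-1-2j},\qquad k\to\infty,
\end{equation}
such that the numbers $\delta_k=\dist(\vartheta_k,\Z+\frac12)$ satisfy
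\begin{equation}
\label{2.4}
K(S,h)\leq C\left(h^2k^2+k^{-4}\delta_k^2\right)+C_Nk^{-N}
\end{equation}
for all small $h$, all large $k$ and all $N$. If in addition $S$ is infinitesimally rigid and $\delta_k\geq k^{-\nu}$ for some $\nu$ and all $k\geq k_0$, then
\begin{equation}
\label{2.5}
K(S,h)\asymp\min_{k\geq k_0}\left(h^2k^2+k^{-4}\delta_k^2\right).
\end{equation}
\end{theorem}

\begin{theorem}[The possible power laws]
\label{th:2.3}
Let $\mathcal P=\{\frac43,2\}\cup\{2-\frac1m : m=2,3,\dots\}$.
\begin{itemize}
\item[(i)] If $S\in\mathcal B$ is integrable and $K(S,h)=h^{p+o(1)}$, then $p\in\mathcal P$.
\item[(ii)] For every $p\in\mathcal P$ there is a surface of revolution $S\in\mathcal B$ with $K(S,h)\asymp h^p$.
\item[(iii)] For a residual set of surfaces of revolution in $\mathcal B$, the lower and upper limits of $\log K(S,h)/\log h$ as $h\to0$ are $4/3$ and $2$.
\end{itemize}
\end{theorem}

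\section{The key lemma}
\label{sec:3}

Fix a Riemannian metric on $M$ with area form $da$. We write $\|\cdot\|$ and $\|\cdot\|_s$ for the norms of $L^2(M)$ and $H^s(M)$. For maps $A,B,C\colon M\to\R^3$ define, in oriented local coordinates,
\begin{equation}
\label{3.1}
[A,B]\,da=d(A\times dB)=(A_{,1}\times B_{,2}-A_{,2}\times B_{,1})\,dx,\qquad T(A,B,C)=\int_M[A,B]\cdot C\,da.
\end{equation}
By Stokes' theorem $T$ is symmetric in its three arguments. The rotation field $\phi$ of an infinitesimal bending of $X$ solves $[X,\phi]=0$. The next lemma gives a variation $V$ of the surface that acts with a definite sign on all approximate solutions of this equation.

\begin{lemma}
\label{lem:3.1}
For every embedding $X_0$ there exist a neighborhood $\mathcal U_0$ of $X_0$, a field $V\in C^\infty(M,\R^3)$ and a number $\beta>0$, such that $T(V,\phi,\phi)\geq\beta$ whenever $X\in\mathcal U_0$ and $\phi\in C^\infty(M,\R^3)$ satisfy
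\begin{equation}
\label{3.2}
\int_M\phi\,da=0,\qquad\|\phi\|=1,\qquad\|\phi\|_1\,\|[X,\phi]\|_{-1}\leq\beta.
\end{equation}
\end{lemma}

\begin{proof}
\textbf{Step 1. Local identities.} Suppose that a piece of $X(M)$ is a graph $x_3=z(x_1,x_2)$ in some orthonormal coordinates. Put $\phi'=(\phi_1,\phi_2)$ and $q=\phi_3-\nabla z\cdot\phi'$, so that $\phi=dX(\phi')+qe_3$. If $[X,\phi]\,da=F\,dx$, then writing out the components in (\ref{3.1}) gives
\begin{equation}
\label{3.3}
\dv\phi'=F_3,\qquad \nabla q+(\nabla^2z)\phi'=-F'-F_3\nabla z.
\end{equation}
The third component of $[\phi,\phi]\,da$ is $2\det\nabla\phi'\,dx$, and
$$2\det\nabla\phi'=2\dv(\phi'\dv\phi')-\dv\dv(\phi'\otimes\phi').$$
Therefore every test function $f$ supported in the piece satisfies
\begin{equation}
\label{3.4}
T(fe_3,\phi,\phi)=-\int\nabla^2f(\phi',\phi')\,dx+O\left(\|\phi\|_1\|[X,\phi]\|_{-1}\right).
\end{equation}
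The left hand side does not change if a constant is subtracted from $\phi$.

\smallskip\noindent
\textbf{Step 2. Passage to the limit.} Consider sequences $(X^i,\phi^i)$ that satisfy (\ref{3.2}) with $\beta=\beta_i\to0$, and for which $X^i\to X_0$ in $C^\infty$. Let $\mathcal L$ be the set of all limits $(\phi,\mu)$ of $(\phi^i,\phi^i\otimes\phi^i\,da)$ along such sequences, taken weakly in $L^2$ and weakly in the sense of measures. By a diagonal argument $\mathcal L$ is a compact metrizable space.

Every smooth field $V$ is a finite sum of fields $fe$, where $e$ is a constant unit vector and $f$ is supported in a piece of $X_0(M)$ that is a graph in the direction $e$. The graph coordinates of $X^i$ converge smoothly to those of $X_0$. Hence by (\ref{3.4}) the numbers $T(V,\phi^i,\phi^i)$ converge to a limit $J_V(\phi,\mu)$, which is linear in $V$ and continuous on $\mathcal L$. It suffices to find $V$ with $J_V>0$ on $\mathcal L$, since the lemma then follows by contradiction.

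Call a compact subset of $\mathcal L$ \textit{bad} if no $J_V$ is strictly positive on it. Bad sets are nonempty. Suppose that $\mathcal L$ is bad. By compactness the intersection of a chain of bad sets is bad, so by Zorn's lemma there is a minimal bad set $\mathcal L'$. It has the following property:
\begin{equation}
\label{3.5}
J_W\geq0\ \text{ on }\mathcal L'\quad\Longrightarrow\quad J_W=0\ \text{ on }\mathcal L'.
\end{equation}
Indeed, otherwise the zero set of $J_W$ is a proper compact subset of $\mathcal L'$, so some $J_V$ is positive on it. Then $J_{V+\lambda W}>0$ on $\mathcal L'$ for large $\lambda$, which is impossible.

We say that $(\phi,\mu)$ is \textit{trivial} on a connected open set if $\phi=c$ and $\mu=c\otimes c\,da$ there, for a constant $c$. This means that $\phi^i\to c$ in $L^2_{loc}$ on that set. Identify $M$ with $S=X_0(M)$. Let $\Lambda\subset S$ be the compact set of points that have no neighborhood on which all elements of $\mathcal L'$ are trivial. Since the $\phi^i$ have mean zero and norm one, $\Lambda$ is not empty. We will show that this contradicts (\ref{3.5}).

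We need one observation. By (\ref{3.3}), $\nabla q^i$ is precompact in $H^{-1}_{loc}$, so $q^i\to q$ strongly in $L^2_{loc}$. The limit solves (\ref{3.3}) with $F=0$. Consequently, \textit{if $(\phi^i)'$ converges strongly to a constant on a disc, then the limit is trivial on that disc.}

\smallskip\noindent
\textbf{Step 3. The set $\Lambda$ contains no elliptic point.} Consider a graph piece on which $\nabla^2z$ is definite, and let $\chi\geq0$ be a test function. Multiply the second equation in (\ref{3.3}) by $\chi(\phi^i)'$, integrate by parts and use the first equation. The terms containing $F$ tend to zero by (\ref{3.2}), and we get
$$\lim_{i\to\infty}\int\chi\,\nabla^2z\left((\phi^i)',(\phi^i)'\right)=\int q\,\nabla\chi\cdot\phi'=\int\chi\,\nabla^2z(\phi',\phi').$$
Thus $(\phi^i)'\to\phi'$ strongly in $L^2_{loc}$. By (\ref{3.3}), locally $\phi'=\nabla^\perp w$ with $\dv(\cof\nabla^2z\,\nabla w)=0$. Hence $w$ is smooth and $\cof\nabla^2z:\nabla^2w=0$. This forces $\det\nabla^2w\leq0$, with equality only where $\nabla^2w=0$.

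For $f\leq0$ we obtain $J_{fe_3}=2\int f\det\nabla^2w\geq0$. By (\ref{3.5}), every element of $\mathcal L'$ has $\nabla^2w=0$ on $\{f<0\}$. It is therefore trivial on the discs contained in this set, as claimed.

\smallskip\noindent
\textbf{Step 4. A transversal supporting plane.} \textit{There is a unit vector $\xi$ such that $\xi\cdot x$ attains its maximum over $\Lambda$ at a single point, and $\xi$ is not normal to $S$ at that point.}

The support function of $\Lambda$ is differentiable almost everywhere, so the maximum point $x(\xi)$ is unique for almost every $\xi$. Suppose that $n(x(\xi))=\pm\xi$ for all such $\xi$. By Sard's theorem we can choose one of them, $\xi_0$, so that $\pm\xi_0$ are regular values of $n$. By Step 3 we have $K_G<0$ at $x(\xi_0)$.

As $\xi\to\xi_0$ we have $x(\xi)\to x(\xi_0)$. So for almost every $\xi$ near $\xi_0$, the point $x(\xi)$ is given by the local inverse of the Gauss map. Since $\Lambda$ is closed, it contains a neighborhood of $x(\xi_0)$ in $S$. This is impossible, because $\xi_0\cdot x$ has a saddle point there.

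\smallskip\noindent
\textbf{Step 5. Conclusion.} Take $\xi$ from Step 4. Choose coordinates in which $x(\xi)=0$, $\xi=e_1$, and $e_3$ is transversal to $S$ at $0$. For small $a$ and still smaller $b$, a piece of $S$ is a graph over $R=(-b,b)\times(-2a,2a)$, and the part of $\Lambda$ in this piece lies over $R'=(-b,0]\times[-a,a]$. The open set $R\setminus R'$ is connected. So each element of $\mathcal L'$ is trivial on it, with some constant $c$.

Let $G$ be a smooth convex function on $\R$ that vanishes exactly on $(-\infty,0]$. For small $\epsilon>0$ the convex function $G(x_1+b/2+\epsilon(x_1^2+x_2^2))$ vanishes on $R\cap\{x_1\leq-3b/4\}$. Multiply it by a function in $C_c^\infty(R)$ that equals one near $[-3b/4,0]\times[-a,a]$. We obtain $f\in C_c^\infty(R)$ with $\nabla^2f\geq0$ on $R'$ and $\nabla^2f>0$ on a disc $D$ centered at $0$. Applying (\ref{3.4}) to $\phi^i-c$ gives
$$J_{-fe_3}=\lim_{i\to\infty}\int_R\nabla^2f\left((\phi^i-c)',(\phi^i-c)'\right)dx\geq0\qquad\text{on }\mathcal L',$$
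because in $R$ the limit of $(\phi^i-c)\otimes(\phi^i-c)$ is carried by $R'$. By (\ref{3.5}) this quantity is zero, so $(\phi^i)'\to c'$ in $L^2_{loc}(D)$. Thus all elements of $\mathcal L'$ are trivial on $D$, which contradicts $0\in\Lambda$.
\end{proof}

\section{Proof of the main results}
\label{sec:4}

We first pass from the shell to its mid-surface. For a displacement $Y\colon M\to\R^3$, let $\gamma(Y)=\sym(dX\cdot dY)$ be its strain. If $\gamma(Y)$ is regarded as a one-form with tangential values, there is a unique field $\phi$ with $dY=\phi\times dX+\gamma(Y)$. Let $\bar\phi$ be the mean of $\phi$, and let $|Y|_*$ be the distance in $H^1$ from $Y$ to the infinitesimal rigid motions. Then
\begin{equation}
\label{4.1}
\|[X,\phi]\|_{-1}\leq C\|\gamma(Y)\|,\qquad\|\phi\|_1\leq C\|Y\|_2,\qquad|Y|_*\leq C\left(\|\phi-\bar\phi\|+\|\gamma(Y)\|\right).
\end{equation}

\begin{lemma}
\label{lem:4.1}
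For small $h$, and locally uniformly in $X$,
\begin{equation}
\label{4.2}
K(X,h)\asymp\kappa(X,h):=\inf_Y\frac{E(Y)}{|Y|_*^2},\qquad E(Y)=\|\gamma(Y)\|^2+h^2\|Y\|_2^2.
\end{equation}
\end{lemma}

\begin{proof}
A normal displacement oscillating at frequency $h^{-1/2}$ shows that $\kappa\leq Ch$. Given $Y$, put $u(x+tn)=Y+t\,\phi\times n$. Then $\nabla u$ differs from the skew-symmetric matrix $\phi\times$ by $O(|\gamma(Y)|+h|d\phi|)$. By (\ref{4.1}),
$$\|e(u)\|_{L^2(\Omega)}^2\leq ChE(Y),\qquad\min_A\|\nabla u-A\|_{L^2(\Omega)}^2\geq ch|Y|_*^2-ChE(Y).$$
Since $\kappa$ is small, this gives $K\leq C\kappa$.

Conversely, given $u$, let $\tilde u$ be its mollification at radius $h/4$, and put $Y=\tilde u|_S$. For $x\in S$, Korn's inequality holds on $Q_x=\Omega\cap B(x,h)$ with a uniform constant. Therefore
$$h^3|e(\tilde u)(x)|^2+h^5|\nabla^2\tilde u(x)|^2+\|\nabla u-\nabla\tilde u(x)\|_{L^2(Q_x)}^2\leq C\|e(u)\|_{L^2(Q_x)}^2.$$
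After subtracting a rigid motion, we may assume that $\tilde u$ and the skew part of $\nabla\tilde u$ have mean zero on $S$. Integrate the last inequality over $x\in S$. The first two terms and the Poincar\'e inequality give $hE(Y)\leq C\|e(u)\|_{L^2(\Omega)}^2$. A skew-symmetric matrix is determined by its restriction to a plane, so the third term gives
$$\min_A\|\nabla u-A\|_{L^2(\Omega)}^2\leq C\|e(u)\|_{L^2(\Omega)}^2+Ch|Y|_*^2\leq C(1+\kappa^{-1})\|e(u)\|_{L^2(\Omega)}^2.$$
This proves $K\geq c\kappa$.
\end{proof}

In particular $K\geq ch^2$ always, and $K\asymp h^2$ if $S$ is not infinitesimally rigid.

\begin{proof}[Proof of (\ref{2.1}) and (\ref{2.2})]
Take $V,\beta,\mathcal U_0$ from Lemma~\ref{lem:3.1}. Choose $\mathcal U$ and $\tau_0\leq1$ so small that $X+\tau V\in\mathcal U_0$ for $X\in\mathcal U$ and $|\tau|\leq\tau_0$, and that the constants below are uniform. We may assume $\delta\leq1$. Put
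$$\lambda^2=\delta h^{-1/2},\qquad\eta=h\lambda^2\leq h^{1/2}.$$
Let $L$ be a large constant, to be fixed later. Let $\tau_1<\dots<\tau_N$ be a maximal $L\eta$-separated subset of the set in (\ref{2.1}), which we assume to be nonempty. It suffices to show that $N\leq C\lambda^2$, since the set then has measure at most $2L\eta N\leq C\delta^2$.

\smallskip\noindent
\textbf{Almost orthogonality.} Put $X_i=X+\tau_iV$, so that $K(X_i,h)\leq h^2\lambda^2$. By (\ref{4.1}) and (\ref{4.2}) there are smooth fields $\phi_i$ of mean zero with
\begin{equation}
\label{4.3}
\|\phi_i\|=1,\qquad\|\phi_i\|_1\leq C\lambda,\qquad\|[X_i,\phi_i]\|_{-1}\leq Ch\lambda.
\end{equation}
In particular $\lambda\geq c$. For small $h$, Lemma~\ref{lem:3.1} gives $T(V,\phi_i,\phi_i)\geq\beta$. On the other hand, the symmetry of $T$ gives
\begin{equation}
\label{4.4}
(\tau_i-\tau_j)T(V,\phi_i,\phi_j)=T(X_i,\phi_i,\phi_j)-T(X_j,\phi_j,\phi_i)=O(\eta).
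\end{equation}

\smallskip\noindent
\textbf{A cancellation.} For a map $A\colon M\to\R^3$ and a scalar function $w$, define $\{A,w\}\,da=dw\wedge dA$. We claim that
\begin{equation}
\label{4.5}
\phi_i=\{X_i,w_i\}+\chi_i+r_i,\qquad\|w_i\|_2+\|\chi_i\|_2\leq C\lambda,\quad\|r_i\|\leq Ch\lambda.
\end{equation}
To see this, drop the index $i$, and let $\zeta$ belong to a partition of unity subordinate to graph pieces over squares. By (\ref{3.3}) and (\ref{4.3}), each of $\dv(\zeta\phi')$ and $\nabla(\zeta q)$ is the sum of a term that is $O(\lambda)$ in $H^1$ and a term that is $O(h\lambda)$ in $H^{-1}$. Expanding in Fourier series, we find $w$ with $\|w\|_{H^2}\leq C\lambda$ such that each of $\zeta\phi'-\nabla^\perp w$ and $\zeta q$ is the sum of a term that is $O(\lambda)$ in $H^2$ and a term that is $O(h\lambda)$ in $L^2$. Now $dX(\nabla^\perp w)$ equals $\{X,w\}$ times the density of $da$. Moving this density and a cutoff inside the bracket produces only a smooth multiple of $w$, which we include in $\chi$. Summing over the partition gives (\ref{4.5}).

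Let $z_i=(w_i,\tau_iw_i,\chi_i)\in H^2(M,\R^5)$, and define $\Psi(w,\tilde w,\chi)=\{X,w\}+\{V,\tilde w\}+\chi$. Then $\phi_i=\Psi z_i+r_i$, and $\Psi$ does not depend on $i$. Moreover,
\begin{equation}
\label{4.6}
|T(V,\Psi z,\Psi z)|\leq C\|z\|_1^2\qquad\text{for all }z\in H^2(M,\R^5).
\end{equation}
For the terms containing $\chi$, this follows from $|T(V,\chi,\psi)|\leq C\|\chi\|_1\|\psi\|$. Each remaining term has the form $T(V,\{A,w\},\{B,\tilde w\})$ with $A,B\in\{X,V\}$. It equals $\int\tilde w\,Dw\,da$ for a scalar differential operator $D$ of order at most three. The third order symbol of $D$ is a multiple of
$$\det\left(dV(\xi^\perp),dA(\xi^\perp),dB(\xi^\perp)\right).$$
Two of the maps $V,A,B$ coincide, so this determinant vanishes. Thus $D$ has order at most two, and (\ref{4.6}) follows.

\smallskip\noindent
\textbf{Counting.} Consider the $N\times N$ matrix $G_{ij}=T(V,\Psi z_i,\Psi z_j)$. By (\ref{4.3}) and (\ref{4.5}), $G_{ij}=T(V,\phi_i,\phi_j)+O(\eta)$. Together with (\ref{4.4}) this gives, for small $h$,
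\begin{equation}
\label{4.7}
G_{ii}\geq\frac\beta2,\qquad|G_{ij}|\leq\frac{C}{L|i-j|}\quad\text{for }i\neq j.
\end{equation}
Split $z_i=z_i^-+z_i^+$, where $z_i^-$ is the projection onto the eigenfunctions of the Laplacian of $M$ with eigenvalue at most $L^2\lambda^2$. Then $\|z_i^+\|_1\leq C/L$. Let $\Pi$ be the orthogonal projection of $\R^N$ onto $\{a : \sum a_iz_i^-=0\}$. By Weyl's law its rank is at least $N-CL^2\lambda^2$.

Apply (\ref{4.6}) to $\sum a_iz_i=\sum a_iz_i^+$, and sum over the vectors $a$ of an orthonormal basis of the range of $\Pi$. We get
$$\tr(\Pi G)\leq C\sum_i\|z_i^+\|_1^2\leq CN/L^2.$$
By (\ref{4.7}), the off-diagonal part of $G$ has Hilbert--Schmidt norm at most $C\sqrt N/L$. Hence
$$\tr(\Pi G)\geq\tfrac\beta2\left(N-CL^2\lambda^2\right)-CN/L.$$
The constants $C$ here do not depend on $L$. Fixing $L$ large we obtain $N\leq C\lambda^2$, which proves (\ref{2.1}).

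\smallskip\noindent
\textbf{Almost every surface.} Apply (\ref{2.1}) with $h=2^{-j}$ and $\delta=j^{-1/2-\epsilon}$, for rational $\epsilon>0$. The quantity $\kappa$ changes by a factor of at most $4$ on a dyadic interval of $h$. So by the Borel--Cantelli lemma, (\ref{2.2}) holds for $X+\tau V$ for almost every $\tau\in[-\tau_0,\tau_0]$. The set of exceptional embeddings is Borel, because $\kappa$ is continuous in $X$. Its part in $\mathcal U$ meets every line parallel to $V$ in a set of measure zero, and is therefore null. Countably many neighborhoods $\mathcal U$ cover all embeddings.
\end{proof}

We turn to the class $\mathcal B$. Write $S=\{\omega/\sigma(\omega) : \omega\in\mathbb S^2\}$ with $\sigma>0$. Using covariant derivatives on the unit sphere, put
\begin{equation}
\label{4.8}
B=\nabla^2\sigma+\sigma I,\qquad Pw=P_\sigma w=\cof B:(\nabla^2w+wI).
\end{equation}
The tensor $B$ is a nonvanishing multiple of the second fundamental form of $S$, and $\dv\cof B=0$. Hence $P$ is formally self-adjoint, and it is elliptic outside the belt. It annihilates the linear functions. We write $w\perp\omega$ when $w$ is orthogonal to all linear functions.

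\begin{lemma}
\label{lem:4.2}
The surface $S$ is infinitesimally rigid if and only if all smooth solutions of $Pw=0$ are linear. Moreover,
\begin{equation}
\label{4.9}
K(S,h)\asymp\inf_{w\perp\omega}\frac{\|Pw\|_{-2}^2+h^2\|w\|_2^2}{\|w\|_1^2}.
\end{equation}
\end{lemma}

\begin{proof}
Write $Y=w\omega+Y_T$ with $Y_T$ tangent to $\mathbb S^2$, and put $Z=\sigma Y_T-w\nabla\sigma$. Differentiation gives
$$\sigma^2\gamma(Y)=\sym\nabla Z+wB.$$
Rotations correspond to $w=0$ with $Z$ a Killing field, and translations produce all linear functions $w$.

The symmetric tensors orthogonal to all $\sym\nabla Z$ are the divergence free ones, and these are the tensors $\cof(\nabla^2f+fI)$. Indeed, the cofactor of such a tensor is a closed $\R^3$-valued one-form $d\xi$, and one takes $f=\xi\cdot\omega$. Also $\|\nabla^2f+fI\|\asymp\|f\|_2$ for $f\perp\omega$. By duality,
$$\min_Z\|\sym\nabla Z+wB\|=\sup_{f\perp\omega}\frac{\int w\,Pf}{\|\nabla^2f+fI\|}\asymp\|Pw\|_{-2}.$$
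The minimizer $Z_w$ orthogonal to the Killing fields solves an elliptic system, and $w\mapsto Z_w$ is a pseudodifferential operator of order $-1$. Finally, for $w\perp\omega$ we have $c\|w\|_1\leq|Y|_*\leq C(\|w\|_1+\|\gamma(Y)\|)$, by Korn's inequality on the sphere. Both assertions follow from these facts and Lemma~\ref{lem:4.1}.
\end{proof}

Near a boundary circle of a belt, choose coordinates $(r,\theta)$ with $H=\{r\geq0\}$ and with conjugate coordinate directions. Then $B$ is proportional to $d\theta^2-r\,b(r,\theta)^2dr^2$, with $b>0$ smooth. After the substitution $r=\xi^2$, the asymptotic lines become the solutions of the regular equation
\begin{equation}
\label{4.10}
d\theta/d\xi=2\xi^2b(\xi^2,\theta),
\end{equation}
one family for $\xi>0$ and the other for $\xi<0$. It follows that belts persist under small smooth perturbations, and that $\Phi$ is a smooth diffeomorphism depending smoothly on the surface.

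We will use the theorem of Herman and Yoccoz \cite{Yo}: \textit{a smooth orientation preserving diffeomorphism of the circle with Diophantine rotation number is smoothly conjugate to a rotation.} We also use the calculus of classical pseudodifferential operators \cite[Section 18.1]{Ho}.

\begin{lemma}
\label{lem:4.3}
Let $S\in\mathcal B$ be integrable and put $\alpha=2\rho$. Then $\alpha>0$, and there are coordinates $(y,\theta)$ near $H$, with $H=[-1,1]\times\R/2\pi\Z$, in which $P$ has the same characteristic set $\Sigma$ as
$$P_0=D_y^2+\alpha^2(y^2-1)D_\theta^2,\qquad D=-i\partial.$$
Let $(\eta,k)$ be the dual variables and $\Sigma_+=\Sigma\cap\{k>0\}$. There are an operator $A$ of order zero, elliptic on $\Sigma_+$, and a real symbol $c(k)\sim\sum_{j\geq0}c_jk^{-2j}$, such that
\begin{equation}
\label{4.11}
\pm A^*PA=P_*:=P_0+c(D_\theta)
\end{equation}
modulo smoothing operators in a conic neighborhood of $\Sigma_+$.
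\end{lemma}

\begin{proof}
\textbf{The coordinates.} On the first boundary circle choose an angle in which $\Phi$ is a rotation. Extend it as a constant along each of the two families of asymptotic lines. This gives two functions $I_\pm$ on the universal cover of $H$. Put $\theta=(I_++I_-)/2$ and $F=(I_+-I_-)/2$. In the interior of $H$ we have $d\theta\wedge dF\neq0$, and $B$ is proportional to $d\theta^2-dF^2$. With a suitable labeling, $F=0$ on the first circle and $F=\pi\rho$ on the second. Since $F$ has no interior critical point, $\rho>0$ and $0\leq F\leq\pi\rho$. Define $y$ by
$$F=\alpha\int_{-1}^y\sqrt{1-s^2}\,ds.$$

Near either boundary circle the functions $I_\pm$ are, up to additive constants, the values at $\pm\xi$ of a first integral of (\ref{4.10}). Its even part is a smooth function of $r=\xi^2$ and the angle. Its odd part is $\xi^3$ times a nonvanishing smooth function of these variables. Hence $(y,\theta)$ are smooth coordinates up to $\partial H$, and we extend them smoothly. On $H$ the tensor $B$ is proportional to $d\theta^2+\alpha^2(y^2-1)dy^2$. Thus the principal symbols of $P$ and $P_0$ vanish on the same set $\Sigma$, both to first order.

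\smallskip\noindent
\textbf{The lower order terms.} We take adjoints with respect to $dy\,d\theta$ on the cylinder, absorbing the ratio of the area forms into $A$. We work near $\Sigma_+$ with operators whose symbol has its homogeneous term of degree $m$ in $i^m\R$, for every $m$. This class contains the real differential operators, and it is closed under products and adjoints. If a self-adjoint operator in the class has odd order, then its principal symbol is both real and imaginary, and so it vanishes.

A first factor $A$ with a positive symbol of degree zero makes the principal symbols in (\ref{4.11}) equal. Suppose that
$$\pm A^*PA=P_0+\sum_{l<j}c_lD_\theta^{-2l}+R,$$
with $R$ of order at most $1-2j$. By the remark above, $R$ has order at most $-2j$, with a real principal symbol $r$. Parametrize $\Sigma_+$ by $y=\cos\xi$ and $\eta=-\alpha k\sin\xi$, and put $\theta'=\theta-\frac\alpha4\sin2\xi$. The Hamilton field of the symbol $p_0$ of $P_0$ is then
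$$H_{p_0}=2\alpha k\,(\partial_\xi-\rho\,\partial_{\theta'}).$$
Let $c_j$ be the mean of $k^{2j}r$ over the torus of the variables $(\xi,\theta')$. The equation $H_{p_0}a=c_jk^{-2j}-r$ has a smooth real solution of degree $-2j-1$. For Diophantine $\rho$ this follows by Fourier series. For a surface of revolution all symbols can be taken independent of $\theta$, and one simply integrates in $\xi$.

Extend $a$ off $\Sigma_+$ and multiply $A$ on the right by $1+\mathrm{Op}(ia)$. The principal symbol of the remainder becomes $c_jk^{-2j}-2bp_0$, with $b$ real of degree $-2j-2$. A further factor $1+\mathrm{Op}(b)$ removes the last term. This completes the induction, and asymptotic summation gives $A$ and $c$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{th:2.2}]
On the $k$-th Fourier mode, $k>0$, the operator $P_*$ is a harmonic oscillator in $y\in\R$. Its eigenvalues are
\begin{equation}
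\label{4.12}
2\alpha k\left(n+\tfrac12-\vartheta_k\right),\quad n=0,1,\dots,\qquad\text{where}\quad\vartheta_k=\rho k-\frac{c(k)}{2\alpha k}.
\end{equation}
This defines the sequence (\ref{2.3}). For large $k$ the smallest modulus of an eigenvalue is $2\alpha k\delta_k$.

\smallskip\noindent
\textbf{The Ansatz.} Let $\psi_k$ be the corresponding normalized eigenfunction, a Hermite function of $\sqrt{\alpha k}\,y$ times $e^{ik\theta}$. Its eigenvalue is $O(k)$. So with the semiclassical parameter $1/k$ it is concentrated, up to $O(k^{-\infty})$, on a compact subset of $\Sigma_+$ \cite{Zw}. Put $w=A\psi_k$. By (\ref{4.11}) and the ellipticity of $A$,
$$\|w\|_s\asymp k^s\quad\text{for every }s,\qquad\|Pw\|_{-2}\leq Ck^{-1}\delta_k+O(k^{-\infty}).$$
The projection of $w$ onto the linear functions is $O(k^{-\infty})$, and complex test functions are allowed in (\ref{4.9}). This gives (\ref{2.4}).

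The displacement $Y$ determined by $(w,Z_w)$ is $O(k^{-\infty})$, with all its derivatives, outside any neighborhood of $H$. We can therefore cut it off. By Lemma~\ref{lem:4.1}, \textit{the bound (\ref{2.4}) holds for every closed surface that coincides with $S$ near $H$.}

\smallskip\noindent
\textbf{The lower bound.} Increasing $k_0$ does not affect (\ref{2.5}) for small $h$, so we may take $k_0$ large. Let $w$ be real. Let $\Gamma$ be a cutoff of order zero that equals the identity microlocally near $\Sigma_+$ and is microsupported in a small conic neighborhood of it. Put $v=\Gamma A^{-1}w$, where $A^{-1}$ is a microlocal parametrix, and let $v_k(y)$ be the Fourier coefficients of $v$. Then $w=Av+\overline{Av}+Qw$, where $Q$ has order zero and is microsupported away from $\Sigma$. Moreover,
$$P_*v=\Gamma A^*(\pm Pw)+[P_*,\Gamma]A^{-1}w$$
up to a smoothing term, and the commutator is microsupported away from $\Sigma$ as well.

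On the microsupport of $\Gamma$ we have $|\eta|\leq Ck$, so there Sobolev norms are measured by powers of $k$. The ellipticity of $P$ off $\Sigma$ and (\ref{4.12}) now give, for all $s$ and $N$,
\begin{align}
\label{4.13}
\|Qw\|_{s+2}^2+\sum_{k\geq k_0}k^{2s+2}\delta_k^2\|v_k\|^2&\leq C\left(\|Pw\|_s^2+\|w\|_{-N}^2\right),\\
\label{4.14}
\|w\|_s^2&\leq C\Big(\sum_{k\geq k_0}k^{2s}\|v_k\|^2+\|Qw\|_s^2+\|w\|_{-N}^2\Big).
\end{align}
These inequalities hold for distributions. Since $\delta_k\geq k^{-\nu}$, they imply
\begin{equation}
\label{4.15}
\|w\|_{s-\nu}\leq C\left(\|Pw\|_s+\|w\|_{-N}\right).
\end{equation}
Thus all distributional solutions of $Pw=0$ are smooth, and by rigidity they are linear. Take $s=-2$ and $N>2+\nu$. The usual compactness argument then yields $\|w\|_{-N}\leq C\|Pw\|_{-2}$ for $w\perp\omega$.

Let $m(h)$ be the minimum in (\ref{2.5}), and let $E$ be the numerator in (\ref{4.9}). By (\ref{4.13}) with $s=-2$,
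$$m(h)\sum_{k\geq k_0}k^2\|v_k\|^2\leq\sum_{k\geq k_0}\left(h^2k^4+k^{-2}\delta_k^2\right)\|v_k\|^2\leq CE.$$
By interpolation, $\|Qw\|_1^2+\|w\|_{-N}^2\leq C\|Pw\|_{-2}\|w\|_2\leq CE/h$. Since $m(h)\leq Ch^{4/3}$, the estimate (\ref{4.14}) with $s=1$ gives $m(h)\|w\|_1^2\leq CE$. Together with (\ref{2.4}), this proves (\ref{2.5}).
\end{proof}

\begin{proof}[Proof of Theorem~\ref{th:2.3}]
\textbf{Step 1. Proof of (i).} Assume $p<2$. Then $S$ is infinitesimally rigid. By (\ref{2.4}), $p\geq4/3$, and $\delta_k$ is bounded below by a power of $k$ for large $k$. So (\ref{2.5}) holds. Write
$$p=2-\frac{2}{3+\nu},\qquad\nu\geq0.$$
We must show that $\nu$ is zero or an odd integer.

Taking $h=k^{-3}\delta_k$ in (\ref{2.5}) gives $\delta_k\geq k^{-\nu-o(1)}$. It follows that the minimizer in (\ref{2.5}) satisfies $k=h^{-1/(3+\nu)+o(1)}$ and $\delta_k=k^{-\nu+o(1)}$. Hence there is a sequence with
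\begin{equation}
\label{4.16}
2k_i\leq k_{i+1}\leq k_i^{1+o(1)},\qquad\delta_{k_i}=k_i^{-\nu+o(1)}.
\end{equation}

Suppose that $\rho$ is rational. On each residue class modulo its denominator, either $\delta_k$ is eventually bounded below, or it is the modulus of an asymptotic series in odd powers of $1/k$. The claim follows.

Suppose that $\rho$ is irrational. Then $\dist(k\rho,\Z+\frac12)<3/k$ for infinitely many $k>0$ \cite[Theorem 440]{HW}, so $\nu\geq1$. Assume $\nu>1$. Let $l_i\in\Z+\frac12$ be nearest to $\vartheta_{k_i}$, and put $z_i=(k_i,l_i)$ and $q(k,l)=k(l-\rho k)$. By (\ref{2.3}) and (\ref{4.16}), $q(z_i)=b_0+O(k_i^{-\epsilon})$ for some $\epsilon>0$. For $0<|i-j|\leq3$, the determinants
$$z_i\wedge z_j=\frac{k_i}{k_j}q(z_j)-\frac{k_j}{k_i}q(z_i)$$
belong to $\frac12\Z$ and are bounded by $k_i^{o(1)}$. If $b_0=0$ they eventually vanish, which makes $\rho$ rational. So $b_0\neq0$, and by (\ref{4.16}) they are eventually nonzero.

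Every binary quadratic form $q'$ satisfies the interpolation formula
$$q'(z_{i+3})=\sum_{s=0}^2\lambda_s\,q'(z_{i+s}),\qquad\lambda_s=\prod_{0\leq s'\leq2,\ s'\neq s}\frac{z_{i+3}\wedge z_{i+s'}}{z_{i+s}\wedge z_{i+s'}}.$$
Taking $q'=q$ we get $\sum\lambda_s=1+O(k_i^{-\epsilon+o(1)})$. This sum is a rational number with denominator at most $k_i^{o(1)}$, so it equals $1$ for large $i$. Consequently, the rational quadratic form $q_*$ that equals $1$ at three consecutive $z_i$ equals $1$ at all later ones.

Thus $q_*(1,l_i/k_i)=k_i^{-2}$ and $q_*(1,\rho)=0$. The root $\rho$ is simple because it is irrational. Hence $l_i/k_i$ is a convergent power series in $k_i^{-2}$, and $\vartheta_{k_i}-l_i$ has an asymptotic expansion in odd powers of $1/k_i$. By (\ref{4.16}), $\nu$ is odd.

\smallskip\noindent
\textbf{Step 2. Surfaces of revolution.} In cylindrical coordinates, write the extensions of $\sigma$ and $w$ that are homogeneous of degree one as $rf(z)$ and $r\psi(z,\theta)$, where $z=x_3/r$. Put $a=f-zf'$. Computing the Hessians on the cylinder $r=1$, one finds that up to positive factors
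\begin{equation}
\label{4.17}
B=f''dz^2+a\,d\theta^2,\qquad Pw=(a\psi_z)_z+f''(\psi_{\theta\theta}+\psi).
\end{equation}
For a surface in $\mathcal B$ the function $a$ does not vanish, so $a>0$. Moreover,
$$\rho=\frac1\pi\int_{\{f''<0\}}\sqrt{-f''/a}\,dz.$$
Replacing $\sigma$ by $\sigma+\tau$ increases both $f''$ and $a$. So $\rho$ is strictly decreasing in $\tau$.

On the $k$-th Fourier mode, $-P$ is a Sturm--Liouville operator with discrete spectrum. By Weyl's law it has $\rho k+o(k)$ negative eigenvalues. Therefore, on every small interval of $\tau$, some eigenvalue with $k\geq2$ crosses zero. So the surfaces that are not infinitesimally rigid, and hence have $K\asymp h^2$, are dense among the surfaces of revolution in $\mathcal B$. This is the mechanism found by Cohn-Vossen \cite{CV}.

\smallskip\noindent
\textbf{Step 3. Restoring rigidity.} \textit{If a surface of revolution in $\mathcal B$ has $\delta_k\geq k^{-\nu}$ for large $k$, then an arbitrarily small symmetric perturbation away from $H$ makes it infinitesimally rigid.}

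Let $\chi\geq0$ be a nonzero rotationally symmetric function supported away from $H$. The operators $P_{\sigma+\tau\chi}=P+\tau P_\chi$ have the same normal form as $P$, and they satisfy (\ref{4.15}) uniformly for small $\tau$. Suppose that $(P+\tau_iP_\chi)w_i=0$, where $0\neq\tau_i\to0$, $w_i\perp\omega$ and $\|w_i\|=1$. A subsequence converges in $C^\infty$ to a solution of $Pw=0$. By self-adjointness $\int wP_\chi w_i=0$, and in the limit
$$0=\int wP_\chi w=2\int\chi\det(\nabla^2w+wI).$$
The tensor $B$ is definite on $\{\chi>0\}$. As in Step 3 of Lemma~\ref{lem:3.1}, it follows that $\nabla^2w+wI=0$ there. So $w$ agrees with a linear function on an annulus. By (\ref{4.17}) the Fourier modes of $w$ solve regular ordinary differential equations, and therefore $w$ is linear everywhere. This contradicts $w\perp\omega$ and $\|w\|=1$.

\smallskip\noindent
\textbf{Step 4. The exponent $4/3$, and proof of (iii).} If $\rho$ is rational with odd denominator, then $\delta_k\asymp1$ for large $k$. By Steps 2 and 3 and by (\ref{2.5}), the surfaces with $K\asymp h^{4/3}$ are dense among the surfaces of revolution in $\mathcal B$. So for every $j$, each of the conditions
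$$\kappa>h^{4/3+1/j}\ \text{ for some }h<1/j,\qquad\qquad\kappa<h^{2-1/j}\ \text{ for some }h<1/j$$
defines an open dense set of rotationally symmetric functions $\sigma$. Since $ch^2\leq K\leq Ch^{4/3}$, Baire's theorem gives (iii).

\smallskip\noindent
\textbf{Step 5. The exponents $2-1/m$.} Let $1/\rho$ be a large even integer. Put $\alpha=2\rho$, $j=m-2$ and $U(y)=\sum_{l=0}^j\tau_ly^{4l}$, with small parameters $\tau_l$. On $[-2,2]$ solve
$$g_0''=Ug_0,\qquad g_1''=\left(\alpha^2(y^2-1)+U\right)g_1,\qquad g_0(0)=g_1'(0)=0,\quad g_0'(0)=g_1(0)=1.$$
The function $z=g_0/g_1$ is close to $y$. Define $f(z)$ by $f(0)=1$, $f'(0)=0$ and $f''=\alpha^2(y^2-1)g_1^2/z_y$. Then $a=g_1^2z_y$, since the two sides have the same derivative and agree at $0$. This describes a nearly cylindrical surface with the belt $\{|y|\leq1\}$. We close it up by two strictly convex caps to get a surface in $\mathcal B$.

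The substitution $\psi=v/g_1$ in (\ref{4.17}) turns $Pw$ into a nonvanishing multiple of $(P_0+U)v$. So the induction in Lemma~\ref{lem:4.3} may be started from $P_0+U$. If we make fixed linear choices at each step, the numbers $c_l$ and the homogeneous terms of the symbol of $A$ are polynomials in $\tau=(\tau_0,\dots,\tau_j)$. For $\tau=0$ we have $A=I$ and $c_l=0$. The part of (\ref{4.11}) that is linear in $\tau$ reads
$$U+\dot A^*P_0+P_0\dot A=\dot c(D_\theta).$$
When $\alpha k$ is an odd integer, $P_0$ has a normalized null function $\psi_k$ in the $k$-th mode. Pairing the last identity with it gives $\dot c(k)=\int U|\psi_k|^2+O(k^{-\infty})$.

The function $u=|\psi_k|^2$ solves $u'''=4\alpha^2k^2\left((y^2-1)u'+yu\right)$. Multiplying by $y^{2l+1}$ and integrating, we see that the moments $\mu_l=\int y^{2l}|\psi_k|^2$ satisfy $\mu_0=1$, $\mu_1=1/2$ and
$$(2l+2)\mu_{l+1}=(2l+1)\mu_l+\frac{(2l+1)(2l)(2l-1)}{4\alpha^2k^2}\,\mu_{l-1}.$$
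Thus $\mu_{2l}$ is a polynomial in $k^{-2}$ of degree exactly $l$. The Jacobian of $\tau\mapsto(c_0,\dots,c_j)$ at $0$ is therefore triangular and invertible. So we can choose a small $\tau$ with $c_0=\dots=c_{j-1}=0$ and $c_j\neq0$.

For this surface and large $k$, we have $\delta_k\asymp k^{-1-2j}$ on the arithmetic progression where $\alpha k$ is odd, and $\delta_k\asymp1$ off it. After the perturbation of Step 3, the formula (\ref{2.5}) gives
$$K\asymp\min_k\left(h^2k^2+k^{-6-4j}\right)\asymp h^{2-1/m}.$$
Together with Steps 2 and 4, this proves (ii).
\end{proof}

\begin{proof}[Proof of the optimality in Theorem~\ref{th:2.1}]
Let $\mathcal D$ be the set of numbers $\rho$ such that $\dist(k\rho,\Z)\geq c_\epsilon k^{-1-\epsilon}$ for every $\epsilon>0$ and all $k\geq1$. It has full Lebesgue measure.

Let $S\in\mathcal B$ have $\rho\in\mathcal D$, and put $N=h^{-1/4}$. Some convergent of $\rho$ has a denominator $d$ with $N^{1-o(1)}\leq d\leq N$. Any $d$ consecutive multiples of $\rho$ are $2/d$-dense modulo one. Hence $\delta_k\leq N^{-1+o(1)}$ for some $k\in[N,2N]$, and (\ref{2.4}) gives
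\begin{equation}
\label{4.18}
K\leq h^{3/2-o(1)}
\end{equation}
for every closed surface that coincides with $S$ near its belt. In view of (\ref{2.2}), it remains to show that the set $\mathcal G$ of embeddings satisfying (\ref{4.18}) is not null.

Take two nearby surfaces of revolution in $\mathcal B$ with different rotation numbers. Attaching handles away from their belts, we get nearby embeddings $X_0$ and $X_0+W$ of $M$. Let $X$ lie in a small neighborhood $\mathcal O$ of $X_0$. For $\tau\in[0,1]$, the surface $X+\tau W$ coincides near its belt with a surface in $\mathcal B$. Its rotation number $\rho(\tau)$ is a continuous nonconstant function of $\tau$.

If $\rho(\tau)\in\mathcal D$, the return map is smoothly conjugate to a rotation. In the conjugating coordinate, the return map at a parameter $\tau'$ differs from this rotation by $O(|\tau'-\tau|)$. Hence $|\rho(\tau')-\rho(\tau)|\leq C_\tau|\tau'-\tau|$. A function that is Lipschitz at each point of a set of measure zero maps this set to a set of measure zero. But the image of $\{\tau : \rho(\tau)\in\mathcal D\}$ contains almost all of an interval. Therefore
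$$\left|\{\tau\in[0,1] : X+\tau W\in\mathcal G\}\right|>0\qquad\text{for every }X\in\mathcal O.$$

Every Borel probability measure on $C^\infty(M,\R^3)$ has a translate $\mu$ with $\mu(\mathcal O)>0$. By Fubini's theorem, $\mu(\mathcal G-\tau W)>0$ for some $\tau$. So $\mathcal G$ is not null.
\end{proof}

\end{document}
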